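\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rdet}{rdet}
\newcommand{\Fl}{\mathbf{Fl}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
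\newcommand{\cV}{\mathcal{V}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[K\"ahler--Einstein metrics on Hessenberg divisors]{K\"ahler--Einstein metrics on regular semisimple Hessenberg divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every regular semisimple Hessenberg variety of codimension one in the variety of complete flags in $\CC^n$, $n\geq 4$, is K-polystable, and so carries a K\"ahler--Einstein metric. This was conjectured by Brosnan, Escobar, Hong, Lee, Lee, Mellit and Sommers. It follows that $M_{0,n+1}/S_n$ is an open subspace of a K-moduli space of Fano varieties.

The proof is by reduction modulo $p$. We show that the Frobenius trace form attached to any such divisor has asymptotically the largest possible rank. To bound its radical we use a resonant operator of the Gaudin model. The eigenvalues of this operator which are $p$-adic units are counted by an integral over a component of an affine Springer fiber.

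We also settle the two remaining parts of the conjecture. The part about the partial flag variety holds, and the part about log pairs fails when the coefficient is close to $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s.intro}

Let $n\geq 4$, and let $\Fl_n$ be the variety of complete flags in $\CC^n$. It has dimension $N=n(n-1)/2$. A matrix $s$ with $n$ distinct eigenvalues determines the regular semisimple Hessenberg varieties
\begin{align*}
X(s)&=\{F_\bullet\in\Fl_n : sF_1\subset F_{n-1}\},\\
Y(s)&=\{(F_1\subset F_{n-1}) : sF_1\subset F_{n-1}\}.
\end{align*}
The first is a divisor in $\Fl_n$, and the second is its image in $\PP^{n-1}\times(\PP^{n-1})^\vee$. Both are smooth Fano varieties.

Brosnan, Escobar, Hong, Lee, Lee, Mellit and Sommers \cite{B+} determined the automorphisms and deformations of these varieties. They showed that the $X(s)$ form an open substack $\mathfrak M_n$ of the stack of smooth Fano varieties, with good moduli space $M_{0,n+1}/S_n$. They then asked how this space is related to K-stability. Their Conjecture~1.10 states that $X(s)$, $Y(s)$ and the pairs $(\Fl_n,cX(s))$, $0<c<1$, are K-polystable for all $s$. In this paper, we decide all three statements.

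\subsection{K-polystability}\label{ss.K}
Our main result concerns $X(s)$.

\begin{theorem}\label{t.main}
For every $n\geq 4$ and every regular semisimple $s$, the Fano manifold $X(s)$ is K-polystable.
\end{theorem}

The theorem makes no genericity assumption on $s$. So it cannot be obtained by treating one very symmetric member of the family and appealing to openness. It has the following consequences.

\begin{corollary}\label{c.main}
Let $n\geq 4$. Then the following hold.
\begin{enumerate}
\item Every $X(s)$ admits a K\"ahler--Einstein metric.
\item The stack $\mathfrak M_n$ is a saturated open substack of the stack of K-semistable Fano varieties. Hence $M_{0,n+1}/S_n$ is an open subspace of the K-moduli space.
\end{enumerate}
\end{corollary}

The other two parts of the conjecture are much easier.

\begin{proposition}\label{p.rest}
Let $n\geq4$ and let $s$ be regular semisimple.
\begin{enumerate}
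\item The variety $Y(s)$ is K-polystable.
\item The pair $(\Fl_n,cX(s))$ is K-unstable for $N/(N+1)<c<1$.
\end{enumerate}
\end{proposition}

We do not determine the exact range of $c$ for which the pair is K-polystable, nor the boundary of $M_{0,n+1}/S_n$ in the K-moduli space.

\subsection{The Frobenius trace form}\label{ss.Frob}
Theorem~\ref{t.main} is deduced from a statement in positive characteristic. Put $\rho=(n-1,\dots,1,0)$ and $\theta=(1,0,\dots,0,-1)$. We index the homogeneous line bundles $\cL(\lambda)$ on $\Fl_n$ so that $V(\lambda)=H^0(\Fl_n,\cL(\lambda))$ has highest weight $\lambda$ when $\lambda$ is dominant. Then $X(s)$ is the zero locus of a section $f=f_s\in V(\theta)$, which depends linearly and equivariantly on $s$. The anticanonical bundle of $X(s)$ is the restriction of $\cL(2\rho-\theta)$.

Now work over an algebraically closed field $\bk$ of characteristic $p$. The trace of Frobenius $F_*\omega^{1-p}\to\cO$ gives a linear form
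\[\Tr: V(2(p-1)\rho)\longrightarrow \bk .\]
We abbreviate $V_r=V((p-1)\rho-r\theta)$. Thus $V_0$ is the Steinberg module, and the form $\Tr(ab)$ on $V_0$ is nondegenerate \cite[\S2.3]{BK}.

\begin{theorem}\label{t.rank}
There is a constant $C$, depending only on $n$, with the following property. Let $p>n$, let $s$ be regular semisimple over $\bk$, and let $0<t<p/2$ be an integer. Then the bilinear form $(a,b)\mapsto\Tr(abf^{2t})$ on $V_t$ has rank at least
\[\dim V_t-\dim V_{p-t}-Cp^{N-1}.\]
\end{theorem}

The main term is optimal. Indeed, $\Tr$ kills all multiples of $f^p$, so the radical of the form contains $f^{p-2t}V_{p-t}$.

\subsection{Relation to earlier work}
The trace pairing was used by Pande \cite{Pa} to study a Frobenius analogue of Tian's alpha invariant. He showed that this invariant is at most $1/2$, and used the Steinberg module to prove equality for complete flag varieties. Theorem~\ref{t.rank} can be viewed as an asymptotic substitute, on $X(s)$, for the nondegeneracy of the Steinberg form.

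Our main external tool is the theorem of Mukhin, Tarasov and Varchenko \cite{MTV2} which identifies the spectrum of the Gaudin model with spaces of quasi-exponentials. The idea of sorting differential equations modulo $p$ according to the components of a nilpotent fiber comes from Mochizuki \cite{Mo} and from Bezrukavnikov and Travkin \cite{BT}. For the Gaudin model modulo $p$, see also \cite{Va}.

The affine Springer fibers which we meet are studied in \cite{KL,GKM,Bo}, and their relation to representation theory in \cite{BBMY}. Degenerations of flag varieties to such fibers appear in \cite{LLLM,FL}, and the lifting in Subsection~\ref{ss.lift} is in the same spirit. The proof of Proposition~\ref{p.rest}(1) is a quotient argument of the kind found in \cite{AGP,Su}.

\subsection{Overview of the paper}\label{ss.overview}
Sections~\ref{s.Z}--\ref{s.gaudin} prove Theorem~\ref{t.rank}. In Section~\ref{s.Z}, we compute an equivariant integral over a variety $Z$ of lattice chains, and find a difference of two Schur polynomials. In Section~\ref{s.quasi}, we interpret its coefficients as numbers of spaces of quasi-exponentials modulo $p$, and we lift these spaces to characteristic zero. A bounded number of auxiliary points in general position keeps the solutions away from the boundary of $Z$. This is what allows $s$ to be arbitrary.

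In Section~\ref{s.gaudin}, we construct an element of the Bethe algebra which, as a differential operator on $\Fl_n$, is divisible by a high power of $f$. Its eigenvalue on each of the lifted spaces is a $p$-adic unit, and Theorem~\ref{t.rank} follows. Section~\ref{s.K} proves Theorem~\ref{t.main} and Corollary~\ref{c.main}, and Section~\ref{s.rest} proves Proposition~\ref{p.rest}.

We put $m=n-2$ and $\kappa=p-2t$ throughout. In Sections~\ref{s.Z}--\ref{s.gaudin}, we also put
\begin{equation}\label{e.exp}
e_1=0,\qquad e_{r+1}=rp-t\quad(1\leq r\leq m),\qquad e_n=(n-1)p-2t=mp+\kappa,
\end{equation}
and we define partitions $\lambda$ and $\lambda'$ by
\[\lambda+\rho=(e_n,\dots,e_1),\qquad \lambda'+\rho=(mp,e_{n-1},\dots,e_2,\kappa).\]
Up to a power of the determinant, $V(\lambda)=V_t$ and $V(\lambda')=V_{p-t}$. After conjugating $s$ and adding a scalar, we may always assume that $s=\mathrm{diag}(s_1,\dots,s_n)$ with the $s_l$ distinct and nonzero.

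\section{A component of an affine Springer fiber}\label{s.Z}

In this section, we work over $\bk$. Let $\tO=\bk[[x]]^n$, regarded as a ring. Put $\tau=(s_1^{-p},\dots,s_n^{-p})$ and $y=\tau x\in\tO$. Let $O=\bk[[x,y]]\subset\tO$, with maximal ideal $\fm$. The part of $O$ of degree $r$ has dimension $\min(r+1,n)$. So $O$ contains $x^{m+1}\tO$ and has colength $N$ in $\tO$.

To a unit $g\in\tO^\times$ we attach the chain of lattices
\[\Lambda(g)=(\Lambda^-\subset\Lambda^0\subset\Lambda^+)=(g\fm\subset gO\subset gO+x^m\tO),\]
of colengths $N+1$, $N$ and $N-1$. These chains form an orbit $Z^\circ\cong\tO^\times/O^\times$. The $\bk[[x]]$-basis $\prod_{l'<l}(y-\tau_{l'}x)$, $1\leq l\leq n$, of $O$ is triangular. Hence $Z^\circ$ is isomorphic to the $N$-dimensional variety of tuples of polynomials
\begin{equation}\label{e.slice}
g=(g_1,\dots,g_n),\qquad g_1=1,\qquad \deg g_l\leq l-2\ \text{ and }\ g_l(0)\neq0\quad(l\geq2).
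\end{equation}
Let $Z$ be the closure of $Z^\circ$ in a product of three Grassmannians. Every point of $Z$ satisfies the closed conditions
\[x^{m+1}\tO\subset\Lambda^-\subset x\tO,\qquad x^m\tO\subset\Lambda^+\subset\tO,\qquad \fm\Lambda^+\subset\Lambda^-\subset\Lambda^0\subset\Lambda^+.\]
For $0\leq\alpha<p$, put
\[\Lambda_\alpha=\begin{cases}\Lambda^0&\text{if }0\leq\alpha<\kappa;\\ \Lambda^+&\text{if }\kappa\leq\alpha<p-t;\\ y^{-1}\Lambda^-&\text{if }p-t\leq\alpha<p.\end{cases}\]
Let $\cQ=\bigoplus_\alpha\tO/\Lambda_\alpha$. This is a vector bundle on $Z$ of rank $pN-tn=|\lambda|+N$. It is equivariant for the torus $T=\mathbb G_m^n$ of constant units. We write $h_1,\dots,h_n$ for the standard characters of $T$, and $\ch_\lambda$ for the Schur polynomial in the $h_l$.

\begin{proposition}\label{p.integral}
We have $\displaystyle\int_Z c^T_{\mathrm{top}}(\cQ)=\ch_\lambda-\ch_{\lambda'}$.
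\end{proposition}

\subsection{Fixed loci of subtori}
We use the following case of the dimension formula for affine Springer fibers \cite{KL,GKM}.

\begin{lemma}\label{l.KL}
Let $\gamma$ be $\varpi$ times a constant diagonal matrix of size $r$ with distinct entries. The complete $\varpi$-periodic chains of $\gamma$-stable lattices in $\bk((\varpi))^r$ form an ind-variety of dimension $\binom r2$.
\end{lemma}

\begin{proof}
Stratify the affine flag variety by the orbits of the upper unitriangular loop group. On each orbit, solve the stability condition by induction on the height of the roots. Every root takes a value of valuation one on $\gamma$, so each positive root contributes one free parameter.
\end{proof}

The key point of this section is the next lemma. Let $T_i\subset T$ be the subtorus on which the $h_l$ with $l\neq i$ all agree. A chain is fixed by $T_i$ if and only if the $i$-th coordinate splits off from each of its lattices.

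\begin{lemma}\label{l.small}
Let $0<a<m$. Consider the locus in $Z^{T_i}$ on which the $i$-th summands of $\Lambda^+$ and $\Lambda^-$ are $x^a\bk[[x]]$ and $x^{a+1}\bk[[x]]$. Its dimension is less than $\binom{n-1}2$.
\end{lemma}

\begin{proof}
For a point of $Z$ and a vector $e\in\Lambda^-$, let $\delta_e(\zeta)\in\bk[\zeta]$ be the determinant, in any bases, of the map
\[(\Lambda^+/x^m\tO)\oplus\bk^m\longrightarrow\Lambda^-/x^{m+1}\tO,\qquad(\phi,c)\mapsto(y-\zeta x)\phi+\sum_{r=0}^{m-1}c_rx^re.\]
We claim that $\delta_e$ is the $m$-th power of a polynomial of degree at most one.

At $\Lambda(1)$, the two quotients are $\bk[x,y]/(x,y)^m$ and $(x,y)/(x,y)^{m+1}$. The substitution $y=\zeta x$ identifies the cokernel of $y-\zeta x$, over $\bk[\zeta]$, with the free module on $x,\dots,x^m$. If $e=e'x+e''y+\cdots$, it follows that $\delta_e$ is a constant times $(e'+e''\zeta)^m$. So the claim holds on $Z^\circ$. It is a closed condition on the total space of the bundle $\Lambda^-/x^{m+1}\tO$, so it holds on $Z$.

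Now take a point as in the statement. We use primes for the summands supported on the other $n-1$ coordinates. For $e\in\Lambda'^-$, we have
\[\delta_e(\zeta)=(\tau_i-\zeta)^{m-a}\,\delta'_e(\zeta),\]
where $\delta'_e$ is the same determinant formed with $\Lambda'^\pm$. Since $0<m-a<m$, the claim forces $\delta_e'(\tau_i)=0$.

Put $\varpi=y-\tau_ix$. This is a uniformizer in each of the remaining coordinates. The vanishing of $\delta'_e(\tau_i)$ for all $e$ says that the nilpotent operator $x$ has no cyclic vector in the $m$-dimensional space $\Lambda'^-/\varpi\Lambda'^+$. So this space has a positive-dimensional family of $x$-stable complete flags. Each of them refines $\Lambda'^+\supset\Lambda'^-\supset\varpi\Lambda'^+$ to a complete chain stable under $x=\varpi\cdot\mathrm{diag}((\tau_l-\tau_i)^{-1})$.

By Lemma~\ref{l.KL}, the pairs $(\Lambda'^-,\Lambda'^+)$ therefore move in a family of dimension less than $\binom{n-1}2$. Finally, $\Lambda'^0$ is one of $\Lambda'^\pm$.
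\end{proof}

\subsection{Proof of Proposition~\ref{p.integral}}
The set $Z^T$ is finite. By the localization theorem for equivariant Chow groups \cite{Br}, we can write $[Z]=\sum_{w\in Z^T}\mathsf m_w[w]$. Here $\mathsf m_w$ is a homogeneous rational function of degree $-N$, whose denominator is a product of characters.

Let $T'\subset T$ be a subtorus, and let $\fp\subset\QQ[h]$ be the ideal generated by the characters trivial on $T'$. After localizing at $\fp$, the class $[Z]$ is a combination of classes of invariant subvarieties $Y\subset Z^{T'}$. The coefficient of $[w]$ in $[Y]$ vanishes if $w\notin Y$. Otherwise it is homogeneous of degree $-\dim Y$ in the generators of $\fp$. Hence
\begin{equation}\label{e.pole}
\ord_\fp\mathsf m_w\geq-\dim_wZ^{T'}.
\end{equation}
Suppose $T'$ has codimension one. Then $Z^{T'}$ is finite unless $T'$ is the kernel of a root, in which case $\dim Z^{T'}\leq1$ by Lemma~\ref{l.KL}. Therefore
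\[\mathsf m_w=c_w/\Delta,\qquad \Delta=\prod_{l<l'}(h_l-h_{l'}),\qquad c_w\in\QQ.\]
We set $c_w=0$ for fixed chains which do not lie in $Z$.

At a fixed point $w$, write $\Lambda^+=\bigoplus_lx^{a_l}\bk[[x]]$. Let $i$ and $i'$ be the coordinates supporting $\Lambda^+/\Lambda^0$ and $\Lambda^0/\Lambda^-$. They are distinct, because $x\Lambda^+\subset\Lambda^-$. The class $c^T_{\mathrm{top}}(\cQ)$ restricts at $w$ to the monomial $h^{E(w)}$, where
\[E_i=pa_i+\kappa,\qquad E_{i'}=pa_{i'},\qquad E_l=pa_l-t\ \text{ and }\ 1\leq a_l\leq m\quad(l\neq i,i').\]
The residues $\kappa$, $0$ and $-t$ are distinct modulo $p$, so $E(w)$ determines $w$. The polynomial
\[\Phi=\sum_wc_wh^{E(w)}=\Delta\int_Zc^T_{\mathrm{top}}(\cQ)\]
is divisible by $\Delta$.

Suppose that $c_w\neq0$. For $T'=T_i$ or $T_{i'}$, we have $\ord_\fp\Delta=\binom{n-1}2$. So \eqref{e.pole} and Lemma~\ref{l.small} give $a_i,a_{i'}\in\{0,m\}$.

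Next, the coefficient of $h_i^{E_i}h_{i'}^{E_{i'}}$ in $\Phi$ is a polynomial in the other $m$ variables. It has the form $\prod_lh_l^{p-t}\cdot\Psi((h_l^p)_l)$, where $\Psi$ has degree at most $m-1$ in each variable and vanishes on all diagonals. So $\Psi$ is a constant multiple of the Vandermonde determinant, and the $a_l$ with $l\neq i,i'$ are a permutation of $1,\dots,m$. As $\sum_la_l=N-1$, we get $a_i+a_{i'}=m$. Two cases remain.
\begin{enumerate}
\item[(I)] $(a_i,a_{i'})=(m,0)$. Then the exponents of $\Lambda^0$ are a permutation of $\rho$, and $E(w)$ is the same permutation of $\lambda+\rho$.
\item[(II)] $(a_i,a_{i'})=(0,m)$. Then $\Lambda^0$ has a repeated exponent, and $E(w)$ is a permutation of $\lambda'+\rho$.
\end{enumerate}

The section $1$ of the rank $N$ bundle $\tO/\Lambda^0$ vanishes only at $\Lambda(1)$, and it vanishes there transversally. So its top Chern class has integral $1$. By localization, $c_w$ is the sign of the permutation in case (I).

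Finally, the group $1+x^m\tO$ fixes $\Lambda^\pm$ and moves $\Lambda^0$ on $Z^\circ$. So the map forgetting $\Lambda^0$ pushes $[Z]$ forward to zero. Its fibers on fixed points are obtained by exchanging $i$ and $i'$, and therefore this exchange changes the sign of $c_w$. It also replaces a permutation of $\lambda+\rho$ by the same permutation of $\lambda'+\rho$. The proposition now follows from the Weyl character formula. \qed

\section{Quasi-exponentials modulo \texorpdfstring{$p$}{p}}\label{s.quasi}

Let $W$ be the ring of Witt vectors of $\bk$, and let $K$ be an algebraic closure of its fraction field. Lift the $s_l$ to $W$. For a tuple of polynomials $P=(P_1,\dots,P_n)$ in $z$, put
\[\Wr(P)=\det\big((\partial_z+s_l)^{r-1}P_l\big)_{r,l}.\]
Up to an exponential factor, this is the Wronskian of the quasi-exponentials $P_le^{s_lz}$. If all $P_l$ are nonzero, then $\Wr(P)$ has degree exactly $\sum_l\deg P_l$, over $\bk$ as well as over $K$. If they are monic, its leading coefficient is the unit $\prod_{l<l'}(s_{l'}-s_l)$.

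Put $M=2N$. For $\mu\in\ZZ^n_{\geq0}$ with $|\mu|=|\lambda|+M$, let $d_\mu$ be the coefficient of $h^\mu$ in
\[(h_1+\dots+h_n)^M(\ch_\lambda-\ch_{\lambda'}).\]
We call $\mu$ \emph{good} if
\[\Big|\sum_{l\in I}\mu_l-\kappa A-tB\Big|>n^2\]
for all proper nonempty subsets $I\subset\{1,\dots,n\}$ and all integers $0\leq A,B\leq2N$.

There are $O(p^{n-2})$ weights $\mu$ which are not good. Counting Gelfand--Tsetlin patterns gives $d_\mu=O(p^{N-n+1})$. Here the constants depend only on $n$. Therefore
\begin{equation}\label{e.good}
\sum_{\mu\text{ good}}d_\mu=n^M(\dim V_t-\dim V_{p-t})+O(p^{N-1}).
\end{equation}
The goal of this section is the following.

\begin{proposition}\label{p.spaces}
There are distinct $u_1,\dots,u_M\in W^\times$ such that, for each good $\mu$, there are at least $d_\mu$ tuples $P$ of monic polynomials over $K$, of degrees $\mu_l$, with the following properties.
\begin{enumerate}
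\item The elements of the span of the $P_le^{s_lz}$ have vanishing orders $e_1,\dots,e_n$ at $z=0$, and $\Wr(P)$ is a constant times $z^{|\lambda|}\prod_a(z-u_a)$.
\item The element $z^{e_n}(1+\psi_1z+\psi_2z^2+\cdots)$ of this span satisfies $\ord_p\psi_{2t}=-(n-1)$.
\end{enumerate}
\end{proposition}

\subsection{Counting in characteristic \texorpdfstring{$p$}{p}}
Let $q_l(\xi)$ be the image of $P_l$ under the linear map
\[z^r\mapsto s_l^{-r}\xi(\xi-1)\cdots(\xi-r+1).\]
This map is invertible over $W$ and preserves degrees. In characteristic zero,
\[\big(P_le^{s_lz}\big)_l=\sum_{i\geq0}\bv(i)\frac{z^i}{i!},\qquad\text{where }\bv(i)=\big(s_l^iq_l(i)\big)_l.\]
Put $q^{(\alpha)}(x)=(s_l^\alpha q_l(\alpha+x))_l$. For a point of $Z$, consider the following linear conditions on the tuples $P$ over $\bk$ with $\deg P_l\leq\mu_l$:
\begin{equation}\label{e.inc}
q^{(\alpha)}\in\Lambda_\alpha\qquad(0\leq\alpha<p).
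\end{equation}

\begin{lemma}\label{l.van}
Let $\mu$ be good, and fix a point of $Z$ for which \eqref{e.inc} has a solution with all $P_l\neq0$. Then the space of solutions has the expected dimension $N+n$. Moreover, taking the coefficients of the $z^{\mu_l}$ maps it onto $\bk^n$.
\end{lemma}

\begin{proof}
The conditions at the points $\xi=\alpha$ define a subsheaf $\cV\subset\bigoplus_l\cO(\mu_l\cdot\infty)$ on $\PP^1$, of degree $|\mu|-|\lambda|-N=N$. The solutions are its global sections. Write $\cV=\bigoplus_r\cO(k_r)$ with $k_1\geq\dots\geq k_n$. It suffices to show that $k_n\geq0$, so suppose $k_n<0$.

If $k_r-k_{r+1}\leq1$ for all $r$, then $\deg\cV\leq N-n$, which is false. Let $r$ be the largest index with $k_r-k_{r+1}\geq2$, and let $\cV'$ be the sum of the first $r$ summands.

Define $(Sq)_l(\xi)=s_l^{-1}\xi\,q_l(\xi-1)$. Then
\[(Sq)^{(\alpha)}=(\alpha+x)q^{(\alpha-1)}\quad(0<\alpha<p),\qquad (Sq)^{(0)}=yq^{(p-1)}.\]
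We have $\Lambda_{\alpha-1}\subset\Lambda_\alpha$ and $y\Lambda_{p-1}\subset\Lambda_0$. So $S$ is a homomorphism from a translate of $\cV$ to $\cV(1)$. By the choice of $r$, it preserves the generic fiber of $\cV'$. Since $S^p=(\xi^p-\xi)\tau$ and the $\tau_l$ are distinct, this generic fiber is a coordinate subspace.

Thus $\cV/\cV'$ is the projection of $\cV$ to a proper nonempty set $I$ of coordinates. Its degree is $\sum_{l\in I}\mu_l-\kappa A-tB$ for some $0\leq A,B\leq2N$. On the other hand, it has a nonzero section by hypothesis, so $k_{r+1}\geq0>k_n$. Consecutive terms of $k_{r+1},\dots,k_n$ differ by at most one, so $|\deg\cV/\cV'|\leq n^2$. This contradicts the goodness of $\mu$.
\end{proof}

Fix a good $\mu$, and form the bundle
\[\mathcal X=\Big(Z\times\prod_l\{P_l\neq0:\deg P_l\leq\mu_l\}\Big)\Big/T\longrightarrow\prod_l\PP^{\mu_l}\]
with fiber $Z$. The conditions \eqref{e.inc} define the zero scheme $\cI$ of a section of the bundle induced by $\cQ$. Let $\mathcal X^\circ\cong Z^\circ\times\{P\text{ monic of degrees }\mu\}$ be the smooth open set on which the chain lies in $Z^\circ$ and $\deg P_l=\mu_l$ for all $l$. By Lemma~\ref{l.van},
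\[\dim\cI\leq M,\qquad\dim(\cI-\mathcal X^\circ)\leq M-1.\]

For $u\in\bk$, the value $\Wr(P)(u)$ is a section of $\cO(1,\dots,1)$. At any given point of $\mathcal X$, it vanishes for only finitely many $u$. So, for general $u_1,\dots,u_M\in\bk$, the subscheme
\[\Gamma=\cI\cap\{\Wr(P)(u_1)=\dots=\Wr(P)(u_M)=0\}\]
is finite and lies in $\mathcal X^\circ$. It is the zero scheme of a section of a bundle of rank $\dim\mathcal X$. By Proposition~\ref{p.integral}, its length is $d_\mu$. We choose the $u_a$ distinct, nonzero, and suitable for all good $\mu$ at once.

\subsection{Lifting to characteristic zero}\label{ss.lift}
Put $\sigma=(s_l^p)_l\in W^n$. For a tuple $g$ as in \eqref{e.slice}, with coefficients in a $W$-algebra, put
\[b_r=\sigma^rg(rp),\qquad F_r=\langle b_0,\dots,b_{r-1}\rangle.\]
Let $\cJ$ be the smooth $W$-scheme of those $g$ for which the leading principal minors of $(b_0,\dots,b_{n-1})$ are invertible. Modulo $p$, these minors are Vandermonde determinants times products of the $g_l(0)$. So the special fiber of $\cJ$ is $Z^\circ$.

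Put $\pi_r=x(x-p)\cdots(x-(r-1)p)$. Define three submodules of $\cO_\cJ[x]^n$ by generators:
\begin{align*}
\tL^0&=\big\langle\pi_r\sigma^{-r}g(x-rp):0\leq r\leq m\big\rangle+\pi_{m+1}\cO_\cJ[x]^n,\\
\tL^+&=\tL^0+\pi_m\cO_\cJ[x]^n,\\
\tL^-&=\tL^++\big\langle\sigma g(x+p)\big\rangle.
\end{align*}
Their images modulo $p$ are $\Lambda^0$, $\Lambda^+$ and $y^{-1}\Lambda^-$, respectively. Evaluating the generators gives
\begin{equation}\label{e.eval}
\begin{aligned}
\sigma^r\phi(rp)&\in F_{r+1}&&\text{for }\phi\in\tL^0,\ 0\leq r\leq m;\\
\sigma^r\phi(rp)&\in F_{r+1}&&\text{for }\phi\in\tL^+,\ 0\leq r<m;\\
\sigma^r\phi(rp)&\in F_{r+2}&&\text{for }\phi\in\tL^-,\ 0\leq r<m.
\end{aligned}
\end{equation}
In characteristic zero, these are $N$, $N-1$ and $N+1-n$ independent conditions. These numbers are the colengths modulo $p$. By Nakayama's lemma, the three quotient modules are locally free near the special fiber.

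So $\cQ$ and the equations \eqref{e.inc} lift. They define a scheme $\widetilde\cI$ of pairs $(g,P)$ with $P$ monic. By Lemma~\ref{l.van}, it is smooth over $W$ along its special fiber, and we replace it by its smooth locus.

We have $\bv(\alpha+rp)=\sigma^rq^{(\alpha)}(rp)$. Comparing \eqref{e.eval} with \eqref{e.exp}, we see that every $K$-point of $\widetilde\cI$ satisfies
\begin{equation}\label{e.schubert}
\bv(i)\in F_r\qquad\text{for }i<e_{r+1},\quad1\leq r<n.
\end{equation}
So the span of the $P_le^{s_lz}$ has a basis with vanishing orders at least $e_1,\dots,e_n$. In particular, $z^{|\lambda|}$ divides $\Wr(P)$. The normalized quotient defines a morphism from $\widetilde\cI_K$ to the space of monic polynomials of degree $M$. The lifts of $(u_a)$ to $W^M$ are Zariski dense. So, by generic smoothness, we can choose a lift such that the fiber over $\prod_a(z-u_a)$ is reduced, for all good $\mu$.

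Let $\widetilde\Gamma\subset\widetilde\cI$ be defined by the equations $\Wr(P)(u_a)=0$. Its special fiber is $\Gamma$, and it is a complete intersection there. So it is flat over $W$ along $\Gamma$. As $W$ is complete and the generic fiber is reduced, $\widetilde\Gamma$ has $d_\mu$ distinct points $(g,P)$ over the valuation ring of $K$. At each of them, $\Wr(P)$ is a unit times $z^{|\lambda|}\prod_a(z-u_a)$. So the vanishing orders are exactly $e_1,\dots,e_n$.

These points have distinct tuples $P$. Indeed, $P$ determines $F_r=\langle\bv(e_1),\dots,\bv(e_r)\rangle$. Suppose that $g$ and $g'$ give the same flag and agree at $0,p,\dots,(r-1)p$. Then their first $r+1$ coordinates coincide, by \eqref{e.slice}. So $\sigma^r(g(rp)-g'(rp))$ is a vector of $F_{r+1}$ whose first $r+1$ coordinates vanish, and hence it is zero. By induction on $r$, we get $g=g'$. This proves Proposition~\ref{p.spaces}(1).

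\subsection{Proof of Proposition~\ref{p.spaces}(2)}
Let $(g,P)$ be one of the points just constructed. Let $\varphi_1,\dots,\varphi_n$ be the basis dual to the integral basis $b_0,\dots,b_{n-1}$. The numbers $\gamma_r=\varphi_r(\bv(e_r))$ are integral. By \eqref{e.schubert}, the coefficient of $z^{|\lambda|}$ in $\Wr(P)$, which is a unit, equals a unit times
\[\prod_r\frac{\gamma_r}{e_r!}\ \prod_{r<r'}(e_{r'}-e_r).\]
Since $p>n$, the product of the differences has valuation $\binom m2$, and $\prod_re_r!$ has valuation $\binom m2+m$. Hence $\sum_r\ord_p\gamma_r=m$.

Now $\bv(e_n)=\sigma^mq^{(\kappa)}(mp)$, and $q^{(\kappa)}\in\tL^+$. By the first line of \eqref{e.eval}, $\gamma_n$ is divisible by $\pi_m(mp)=m!\,p^m$. Therefore $\ord_p\gamma_n=m$, and $\gamma_1$ is a unit.

We have $e_n+2t=(n-1)p$, and
\[\bv((n-1)p)\equiv\sigma^{n-1}\bv(0)=\gamma_1\sigma^{n-1}b_0\equiv\gamma_1b_{n-1}\pmod p.\]
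So $\varphi_n(\bv((n-1)p))$ is a unit. The element of order $e_n$ in the span is proportional to $\sum_i\varphi_n(\bv(i))z^i/i!$. Thus
\[\psi_{2t}=\frac{\varphi_n(\bv((n-1)p))}{((n-1)p)!}\cdot\frac{e_n!}{\gamma_n}.\]
The second factor is a unit, and the first has valuation $-(n-1)$. \qed

\section{A resonant Gaudin operator}\label{s.gaudin}

In this section, we relate the spaces of Proposition~\ref{p.spaces} to the section $f$, and we prove Theorem~\ref{t.rank}. The first two subsections are in characteristic zero.

\subsection{The Bethe algebra}
Let $\fg=\mathfrak{gl}_n$, with standard generators $E_{il}$. Let $\sU$ be the $M$-th tensor power of the vector representation, and write $E^{(a)}_{il}$ for the action on its $a$-th factor. For distinct nonzero $u_1,\dots,u_M$ and any matrix $s$, consider the row determinant
\[\cD=\rdet\Big(\delta_{il}\partial_z-s_{il}-\frac{E_{li}}z-\sum_a\frac{E^{(a)}_{li}}{z-u_a}\Big)_{i,l}.\]
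It is invariant under the simultaneous action of $\GL_n$ on $U(\fg)$, on $\sU$ and on $s$, because the determinant of a Manin matrix is invariant under conjugation \cite{CFR}.

\begin{theorem}[Mukhin--Tarasov--Varchenko \cite{MTV1,MTV2}]\label{t.MTV}
Let $s$ be diagonal with distinct entries, and let $\beta$ be a partition with at most $n$ parts. The coefficients of $\cD$ act on $V(\beta)\otimes\sU$ by commuting operators which preserve weights. Moreover, the following hold.
\begin{enumerate}
\item The joint eigenlines of weight $\mu$ correspond bijectively to the spaces spanned by functions $P_le^{s_lz}$, with $P_l$ monic of degree $\mu_l$, which have vanishing orders $\beta+\rho$ at $0$ and have $\Wr(P)$ proportional to $z^{|\beta|}\prod_a(z-u_a)$. On such a line, $\cD$ acts as the monic differential operator whose kernel is the corresponding space.
\item If $s$ and the $u_a$ are real, the operators are symmetric for a positive definite form, and so they are diagonalizable.
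\end{enumerate}
\end{theorem}

In \cite{MTV2} the weight $\mu$ is dominant. The general case follows by permuting the $s_l$. Part (1) holds over any algebraically closed field of characteristic zero.

Expand at $z=0$:
\[z^n\cD=\sum_{k\geq0}z^k\chi_k(z\partial_z).\]
The polynomial $\chi_0(\xi)$ is the Capelli determinant. It is central, and it acts on a module of highest weight $\beta$ by $\prod_l(\xi-(\beta+\rho)_l)$. Let $\cS_k\subset\CC[\fg]\otimes\End\sU$ be the span of the products of at most $k$ of the elements $s_{il}$ and $E^{(a)}_{il}$. Counting powers of $z$ shows that $\chi_k$ has coefficients in $U(\fg)\otimes\cS_k$.

For a parameter $e$, define $R_0(e)=1$ and
\[R_r(e)=-\sum_{k=1}^r\chi_k(e+r-k)\,R_{r-k}(e)\prod_{i=r-k+1}^{r-1}\chi_0(e+i).\]
Then $R_r(e)$ is an invariant element of $U(\fg)\otimes\cS_r$, defined over $\ZZ[e,u_1^{-1},\dots,u_M^{-1}]$. It is the numerator in the Frobenius method. More precisely, suppose that the kernel of $\cD$ on a joint eigenline contains $z^e(1+\psi_1z+\cdots)$. Then, by induction on $r$, the eigenvalue on that line is
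\begin{equation}\label{e.frob}
R_r(e)=\psi_r\prod_{i=1}^r\chi_0(e+i).
\end{equation}

\subsection{Divisibility by \texorpdfstring{$f$}{f}}
Through the action of $\fg$ on $\cL(\nu)$, the element $R_j(e)$ is a differential operator on the sheaf $\cL(\nu)\otimes\sU$.

\begin{proposition}\label{p.div}
Let $j>M$, and let $\nu\in\ZZ^n$ satisfy $(\nu+\rho)_1=e$ and $(\nu+\rho)_n=e+j$. Then $R_j(e)$ maps $f^{M-j}\cL(\nu)\otimes\sU$ into $\cL(\nu)\otimes\sU$.
\end{proposition}

\begin{proof}
We may work over $\CC$. Write $R_j(e)=\sum_kr_k(e)\otimes A_k$, where the $A_k$ are a basis of weight vectors of $\cS_j$. By invariance, $r_k(e)\in U(\fg)$ has weight $-\wt A_k$.

First let $\beta$ be a partition with $(\beta+\rho)_1=e+j$ and $(\beta+\rho)_2=e$. Then $\chi_0(e+j)$ vanishes on $V(\beta)$. By Theorem~\ref{t.MTV} and \eqref{e.frob}, $R_j(e)$ kills $V(\beta)\otimes\sU$ when $s$ is real, diagonal and regular and the $u_a$ are real. By invariance and Zariski density, this holds for all $s$ and $u_a$. So each $r_k(e)$ kills $V(\beta)$.

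For any $\beta\in\CC^n$ with $\beta_1-\beta_2=j-1$, consider the parabolic Verma module of highest weight $\beta$ attached to the first simple root. In bounded depth, it agrees with $V(\beta)$ when $\beta$ is a partition whose other gaps are large. Such $\beta$ are Zariski dense in the hyperplane. So $r_k((\beta+\rho)_2)$ kills all these parabolic Verma modules.

Next let $\eta\in\CC^n$ satisfy $(\eta+\rho)_1=e+j$ and $(\eta+\rho)_n=e$, where $e$ is now any complex number. Let $v_\eta$ generate the Verma module of highest weight $\eta$. Assume for the moment that no other two entries of $\eta$ differ by an integer. A permutation of $\eta+\rho$ has the form $\beta+\rho$ with $\beta$ as above. So the $r_k(e)$, together with the kernel of the central character of $\eta$, generate a proper two-sided ideal of $U(\fg)$.

Since $\eta$ is dominant, every proper ideal with this central character annihilates the simple module of highest weight $\eta$ \cite[8.5.8]{Di}. So $r_k(e)v_\eta$ lies in the maximal submodule of the Verma module. By the linkage principle, the weights of this submodule are at most $\eta-j\theta$. The weights of $\cS_j$ are at most $j\theta$. Hence
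\begin{equation}\label{e.top}
r_k(e)v_\eta=0\qquad\text{unless }\wt A_k=j\theta.
\end{equation}
By density, \eqref{e.top} remains true without the assumption on the other entries of $\eta$.

Fix a point $o\in\Fl_n$, and take its stabilizer as the Borel subgroup. The part of $\cS_j$ of weight $j\theta$ is spanned by products of $j$ highest root vectors. These vectors are the linear form $s\mapsto f_s(o)$ and $M$ commuting operators on $\sU$ of square zero. So every $A_k$ of weight $j\theta$ is divisible by $f_s(o)^{j-M}$.

The socle $\delta_o$ of the local cohomology module $H^N_o(\cL(\nu))$ is a highest weight vector. Its weight $\eta$ is such that $\eta+\rho$ is $\nu+\rho$ written in reverse order. So \eqref{e.top} shows that $R_j(e)\delta_o$ is divisible by $f_s(o)^{j-M}$.

In local coordinates, write $R_j(e)=\sum_I\partial^I\circ c_I$, with $c_I$ a function on $\Fl_n\times\fg$ valued in $\End\sU$. Then $R_j(e)\delta_o=\sum_I\partial^I\delta_o\otimes c_I(o,s)$, and the $\partial^I\delta_o$ are linearly independent. This holds for every $o$, so each $c_I$ is divisible by $f^{j-M}$.
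\end{proof}

\subsection{Proof of Theorem~\ref{t.rank}}
If $2t\leq M$, then $f^tV_t$ has codimension $O(p^{N-1})$ in $V_0$, and the theorem follows from the nondegeneracy of the Steinberg form. So put $j=2t$ and assume $j>M$.

Take the $u_a$ of Proposition~\ref{p.spaces}, and put $R=R_j(e_n)$. This operator is defined over $W$, and it acts on $V(\lambda)\otimes\sU$. On this module,
\[\prod_{i=1}^j\chi_0(e_n+i)=\prod_{i=1}^{2t}\prod_{r=1}^n(e_n+i-e_r).\]
The factors divisible by $p$ are those with $i=t$ and $1<r<n$, and the one with $i=2t$ and $r=1$. Each has valuation one, so the product has valuation $n-1$. By Theorem~\ref{t.MTV}, \eqref{e.frob} and Proposition~\ref{p.spaces}, at least $\sum_{\mu\text{ good}}d_\mu$ eigenvalues of $R$, counted with multiplicity, are units. By \eqref{e.good}, the reduction $\bar R$ modulo $p$ satisfies
\begin{equation}\label{e.rankR}
\mathrm{rank}\,\bar R\geq n^M(\dim V_t-\dim V_{p-t})-O(p^{N-1}).
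\end{equation}

Now apply Proposition~\ref{p.div} with $\nu=\lambda-((n-1)p,0,\dots,0)$ and $e=-2t$. The operator $R_j(e)\circ f^{M-j}$ is regular on the generic fiber of $\Fl_n$ over $W$, and also on the locus $f\neq0$. So it is regular over $W$, by normality. Modulo $p$, we have $e\equiv e_n$. Moreover, $\cL(\lambda)$ and $\cL(\nu)$ differ by a $p$-th power, and $\fg$ commutes with multiplication by $p$-th powers. We conclude that, over $\bk$,
\[\bar R=D\circ f^{j-M}\]
for some $\cO$-linear map $D:F_*\cL(\lambda+(j-M)\theta)\otimes\sU\to F_*\cL(\lambda)\otimes\sU$.

Let $\mathcal K\subset V_t$ be the space of those $a$ with $\Tr(abf^{j-M})=0$ for all $b\in V_{t-M}$. By duality for Frobenius, $af^{j-M}$ is killed by every homomorphism $F_*\cL(\lambda+(j-M)\theta)\to\cO$ when $a\in\mathcal K$. So the components of the elements of $\bar R(\mathcal K\otimes\sU)$ are killed by every homomorphism $F_*\cL(\lambda)\to\cO$. No nonzero element of $V_t$ has this property, because $f^tV_t\subset V_0$ and the Steinberg form is nondegenerate. Hence $\bar R$ kills $\mathcal K\otimes\sU$.

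By \eqref{e.rankR}, the pairing $\Tr(abf^{j-M})$ on $V_t\times V_{t-M}$ has rank at least $\dim V_t-\dim V_{p-t}-O(p^{N-1})$. It remains to restrict $b$ to the subspace $f^MV_t$, which has codimension $O(p^{N-1})$. \qed

\section{K-polystability of \texorpdfstring{$X(s)$}{X(s)}}\label{s.K}

We return to the complex variety $X=X(s)$. Let $T$ now be the diagonal torus of $\mathbf{PGL}_n$. Let $\iota$ be the involution $F_i\mapsto F_{n-i}^\perp$ defined by the standard quadratic form. It preserves $X$ \cite[Lemma~1.3]{B+}, and it acts on $T$ by inversion. Put $G=T\rtimes\langle\iota\rangle$.

For a prime divisor $E$ over $X$, write $A(E)$ for its log discrepancy and $S(E)$ for the expected vanishing order of $-K_X$ along it. Recall that $E$ is \emph{dreamy} if the Rees algebra of the filtration of the anticanonical ring by $\ord_E$ is finitely generated. We use Zhuang's criterion \cite[Corollary~4.14]{Zh}: a Fano variety with an action of a reductive group is K-polystable if $S(E)<A(E)$ for all invariant dreamy prime divisors $E$ over it.

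Fix a $G$-invariant dreamy $E$, and put $v=\ord_E$, $A=A(E)$ and $S=S(E)$.

\subsection{Preparations in characteristic zero}
The anticanonical ring of $X$ is
\[\mathcal R=\bigoplus_{k\geq0}V(k(2\rho-\theta))\big/fV(k(2\rho-\theta)-\theta).\]
Choose finitely many homogeneous $T$-eigenvectors $a_i\in\mathcal R$ whose initial forms generate $\mathrm{gr}_v\mathcal R$. Choose a term order in which leading monomials have the lowest value of $v$. The standard monomials of degree $k$ in the $a_i$ form a basis $\cB_k$ of $\mathcal R_k$ adapted to $v$. The average of $v$ over $\cB_k$ is $(S+o(1))k$, and its maximum is $O(k)$. Lift the $a_i$ to $T$-eigenvectors on $\Fl_n$. For a monomial $a$, let $\tilde a$ be the corresponding product of lifts.

\begin{lemma}\label{l.ext}
There is a divisorial valuation $w$ on $\Fl_n$, with log discrepancy $A+w(f)$, such that $w(\tilde a)\geq v(a)$ for all monomials $a$.
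\end{lemma}

\begin{proof}
Blow up the center of $v$ in $\Fl_n$ repeatedly, working near its generic point. We reach a smooth model on which the strict transform $\widetilde X$ meets an exceptional divisor $\widetilde E$ transversally along $E$, and no other exceptional divisor contains $E$. By adjunction, $\widetilde E$ has log discrepancy $A$ for the pair $(\Fl_n,X)$. Let $w$ be the monomial valuation with weight $1$ on $\widetilde E$ and an integer weight larger than all $v(a_i)$ on $\widetilde X$. It has log discrepancy $A$ for $(\Fl_n,X)$, and $w(\tilde a_i)\geq v(a_i)$.
\end{proof}

The next lemma is where the involution is used. It is responsible for the strict inequality.

\begin{lemma}\label{l.vertex}
There are a weight $\chi$ of $T$ and a constant $C_1>0$ with the following properties. For $a\in\cB_k$, put $\ell_\pm(a)=\langle\chi,k\chi\mp\wt a\rangle$.
\begin{enumerate}
\item We have $v(a)\leq C_1\ell_+(a)$ and $v(a)\leq C_1\ell_-(a)$.
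\item For each $\delta>0$, the proportion of $a\in\cB_k$ with $\ell_+(a)\leq\delta k$ is bounded away from zero as $k\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The center of $v$ contains a $T$-fixed point. Let $a_+\in\mathcal R_1$ be the extremal weight vector which does not vanish there, and let $\chi$ be its weight. Then $v(a_+)=0$. The section $a_-=\iota^*a_+$ has weight $-\chi$, and $v(a_-)=0$ by invariance.

The weights of $\mathcal R_k$ have length at most $k|\chi|$. So $\ell_\pm\geq0$, with equality only on the line spanned by $a_\pm^k$, where $v=0$. Hence (1) holds on the generators $a_i$ for a suitable $C_1$, and both sides are additive on monomials. For (2), consider the subspace $a_+^{k-k'}\mathcal R_{k'}$, with $k'/k$ small but bounded away from zero.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}
Spread out $s$, the $\tilde a_i$ and a smooth model realizing $w$ over a finitely generated subring of $\CC$. After enlarging this ring, we may assume that the $a_i$ generate $\mathcal R$ over it, and that their relations have a monic Gr\"obner basis over it. We can then reduce to algebraically closed fields of arbitrarily large characteristic $p$. In these reductions, $s$ is regular semisimple, $X$ is integral, every $\cB_k$ is a basis of $\mathcal R_k$, and the conclusions of Lemma~\ref{l.ext} hold.

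Fix a small $\epsilon>0$. Take $p$ large in terms of $\epsilon$, and choose $t$ so that $\kappa=p-2t$ lies between $\epsilon p$ and $2\epsilon p$. The implied constants below are independent of $\epsilon$ and $p$.

For $0\leq i<\kappa$, the weight $(\kappa-1)\rho-i\theta$ is dominant. Choose a torus eigenvector $c_i\in V((\kappa-1)\rho-i\theta)$ which does not vanish identically on $X$. The set
\[\cS=\{f^ic_i\tilde a:0\leq i<\kappa,\ a\in\cB_t\}\subset V_t\]
is linearly independent modulo $f^\kappa V_{p-t}$. By the Weyl dimension formula,
\[\dim V_t-\dim V_{p-t}=\sum_{r=t}^{p-t-1}(\dim V_r-\dim V_{r+1})=(1+O(\epsilon))\,|\cS|,\]
and $|\cS|$ has order $\epsilon p^N$. The form $\Tr(abf^{2t})$ descends to $V_t/f^\kappa V_{p-t}$. So, by Theorem~\ref{t.rank}, its Gram matrix on $\cS$ has rank $(1-O(\epsilon))|\cS|$.

A nonzero term of a nonzero minor of this size gives a bijection between two subsets of $\cS$, each of proportion $1-O(\epsilon)$, such that matched elements pair nontrivially. Consider a matched pair, with underlying monomials $a,b\in\cB_t$. Let $\Sigma$ be the product of the two elements and $f^{2t}$, so that $\Tr(\Sigma)\neq0$.

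The pair $(\Fl_n,\frac1{p-1}\mathrm{div}\,\Sigma)$ is Frobenius split, and hence log canonical \cite[Theorem~3.3]{HW}. By Lemma~\ref{l.ext},
\[v(a)+v(b)+2t\,w(f)\leq w(\Sigma)\leq(p-1)(A+w(f)).\]
Therefore
\begin{equation}\label{e.all}
v(a)+v(b)\leq(2A+O(\epsilon))\,t.
\end{equation}

Since $\Tr$ and $f$ are torus invariant, we also have $\wt a+\wt b=O(\epsilon t)$. So $\ell_-(b)=\ell_+(a)+O(\epsilon t)$. Put $\delta=A/(2C_1)$. If $\ell_+(a)\leq\delta t$, then Lemma~\ref{l.vertex}(1) improves \eqref{e.all} to
\begin{equation}\label{e.some}
v(a)+v(b)\leq(A+O(\epsilon))\,t.
\end{equation}
By Lemma~\ref{l.vertex}(2), this applies to a proportion at least $c-O(\epsilon)$ of the matched pairs, where $c>0$ is independent of $\epsilon$ and $p$.

Average \eqref{e.all} and \eqref{e.some} over the matched pairs and divide by $t$. The unmatched elements affect the result by $O(\epsilon)$. Letting $p\to\infty$, we obtain
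\[2S\leq(2-c)A+O(\epsilon).\]
Letting $\epsilon\to0$ gives $S<A$. By Zhuang's criterion, $X$ is K-polystable. \qed

\begin{proof}[Proof of Corollary~\ref{c.main}]
Part (1) follows from Theorem~\ref{t.main} and \cite{CDS,Ti}. For (2), the stack $\mathfrak M_n$ is open in the stack of smooth Fano varieties, with good moduli space $M_{0,n+1}/S_n$ \cite[Section~7]{B+}. By Theorem~\ref{t.main}, it is an open substack of the K-moduli stack \cite{Xu} consisting of closed points. Every K-semistable variety with the same image as $X(s)$ in the K-moduli space specializes to $X(s)$. So it lies in $\mathfrak M_n$, and $\mathfrak M_n$ is saturated.
\end{proof}

\section{The varieties \texorpdfstring{$Y(s)$}{Y(s)} and the log pairs}\label{s.rest}

In this section, we prove Proposition~\ref{p.rest}. The arguments are independent of Sections~\ref{s.Z}--\ref{s.gaudin}.

\begin{proof}[Proof of Proposition~\ref{p.rest}(1)]
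Let $\xi_l$ and $\eta_l$ be dual homogeneous coordinates, and put $z_l=\xi_l\eta_l$. Then $Y=Y(s)$ is defined by $\sum z_l=\sum s_lz_l=0$, and $-K_Y=\cO(m,m)$. The involution $\iota$ exchanges $\xi_l$ and $\eta_l$. The $z_l$ define a rational quotient of $Y$ by $T$, with target $\PP=\PP^{n-3}$. The hyperplanes $H_l=\{z_l=0\}$ of $\PP$ are in general position.

Let $v$ be a $G$-invariant divisorial valuation on $Y$. Let $\bar v$ be its restriction to $\CC(\PP)$, and put $b=\min_lv(z_l)$. Then
\[v(\xi_l)=v(\eta_l)=\tfrac12\big(b+\bar v(H_l)\big).\]
Take the logarithmic volume form of $(\PP,H_1+\dots+H_m)$ and multiply it by the invariant form on $T$. The resulting form on $Y$ has polar divisor $\sum_{l\leq m}\mathrm{div}\,z_l$ and no zeros. Since $v$ is $T$-invariant, it is monomial over $\bar v$ in the torus coordinates. So the two valuations have the same log discrepancy with respect to these forms, which means that
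\[A_Y(v)=A_\PP(\bar v)+mb.\]
If $\bar v$ were trivial, the $v(\xi_l)$ would all be equal, and hence zero. This would give $A_Y(v)=0$, which is impossible. So $A_\PP(\bar v)>0$.

The part of $H^0(Y,\cO(k,k))$ of weight $\mu=\mu^+-\mu^-$ is $\xi^{\mu^+}\eta^{\mu^-}H^0(\PP,\cO(k-|\mu^+|))$. Its dimension is symmetric in $\mu$. Averaging, we find
\[S_Y(v)=mb+\vartheta\,\frac mn\sum_l\bar v(H_l)+(1-\vartheta)S_\PP(\bar v),\]
where $\vartheta\in(0,1)$ is the limiting average of $|\mu^+|/k$. We have $\sum_l\bar v(H_l)\leq A_\PP(\bar v)$, because the arrangement has normal crossings. We also have $S_\PP(\bar v)\leq A_\PP(\bar v)$, because $\PP$ is K-semistable. As $m<n$, it follows that $S_Y(v)<A_Y(v)$, and Zhuang's criterion applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.rest}(2)]
The divisor $X(s)$ has log discrepancy $1-c$ for the pair. The polarization is $2\rho-c\theta$, and it remains ample after subtracting $\theta$. So the pseudoeffective threshold of $X(s)$ is at least $1$. The expected vanishing order is at least $1/(N+1)$ times this threshold \cite{BJ}. For $c>N/(N+1)$ it exceeds $1-c$, and so $X(s)$ destabilizes the pair.
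\end{proof}

\end{document}
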